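# A proof of Frankl's intersection–union conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, for all $n,t,s$, the largest size of a family of subsets of $[n]$ in which any two members share at least $t$ elements and miss at least $s$ common elements. The maximum is attained by a product of two Katona families on disjoint ground sets, as Frankl conjectured in the 1970s.

## 1. Introduction

A family $\mathcal F\subseteq 2^{[n]}$ is *$t$-intersecting* if $|F\cap F'|\ge t$ for all $F,F'\in\mathcal F$. It is *$s$-union* if $|F\cup F'|\le n-s$ for all $F,F'\in\mathcal F$. Write $\mu(\mathcal F)=2^{-n}|\mathcal F|$ for its density.

Let $\kappa(n,t)$ be the largest density of a $t$-intersecting family, or equivalently of a $t$-union family. Katona's theorem [13] states that, for $n\ge t\ge1$,
$$\kappa(n,t)=2^{-n}\sum_{i\ge (n+t)/2}\binom ni\quad(n-t\text{ even}),\qquad \kappa(n,t)=\kappa(n-1,t)\quad(n-t\text{ odd}).$$

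Katona asked for the largest density $\alpha(n,t,s)$ of a family with both properties. One construction is to split $[n]$ into two parts and take the product of a $t$-intersecting family on the first part with an $s$-union family on the second. Frankl conjectured that this is always optimal, in [7] for $t=s=2$ and in his dissertation in general (see [4, 9]). We prove the conjecture.

**Theorem.** *For all positive integers $t,s$ and all $n\ge t+s$,*
$$\alpha(n,t,s)=\max_{\substack{n_1+n_2=n\\ n_1\ge t,\ n_2\ge s}}\kappa(n_1,t)\,\kappa(n_2,s).$$

**Previous results.** The following cases were known; see [4, 9] for the history.

* The case $t=s=1$ is the IU-theorem of Daykin–Lovász [5] and Seymour [14], a consequence of the Harris–Kleitman inequality.
* Frankl [7] settled $\min(t,s)=1$.
* Bang, Sharp and Winkler [3] settled $n-t-s\le3$.
* Frankl and Wang [10] settled $n-t-s=4$, and $n-t-s$ up to order $(t+s)^{1/3}$.
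* Chang, Frankl and Wang [4] recently settled $t,s\geq 2$ and $n\ge 2^{15}(t+s-2)^3$, using analysis of Boolean functions.

Even for $t=s=2$, these results leave the range $9\le n<2^{18}$ open. Our proof covers all parameters. It relies only on Katona's theorem and standard properties of shifting.

**Method.** We combine two ideas that are used separately by Wu, Liu, Feng and Li [15]. The first is to treat an intersection–union condition through the negative correlation of an up-set $U$ and a down-set $D$. The second is a weighted form of the *necessary intersection point* method of Gupta, Mogge, Piga and Schülke [12]. In that method one takes an extremal configuration whose last necessary coordinate is as early as possible, and then removes that coordinate without losing weight.

Here each of $U$ and $D$ supplies the weights for the other. Suppose the coordinates needed by $U$ overlap those needed by $D$. We remove one or two coordinates from one of the families, which has a cost. Two gains offset this cost: some negative correlation disappears, and the other family can make full use of the freed coordinates. A comparison of two binomial quantities tells us which family should give way.

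The local operations descend from the generating-set and pushing–pulling methods of Ahlswede and Khachatrian [1, 2]; see also Filmus [6]. The reduction to odd $n-t-s$ appears in [4].

## 2. Preliminaries

We identify sets with vectors $\omega\in\{-1,1\}^n$, writing $+$ for membership, and put $S(\omega)=\sum_i\omega_i$. Thus $t$-intersecting means that any two members have $t$ common pluses, and $s$-union means that any two have $s$ common minuses. A family on a subset of the coordinates is identified with its cylinder in the whole cube, which affects neither property. All congruences are modulo $2$. A function $f$ is *antisymmetric* if $f(-\omega)=-f(\omega)$.

For $i<j$, a *left shift* replaces $(\omega_i,\omega_j)=(-,+)$ by $(+,-)$. A family closed under this operation is *$(i,j)$-stable*. It is *shifted* if it is $(i,j)$-stable for all $i<j$. A function is *shifted* if it never decreases under a left shift.

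The usual compression $C_{ij}$ applies this left shift to each member whose image is not already in the family. It preserves the properties of being $t$-intersecting, $s$-union, an up-set or a down-set (see [8]). Also $\mu(C_{ij}U\cap C_{ij}D)\ge\mu(U\cap D)$, as one checks on each orbit of the transposition $(i\,j)$.

For functions $f,g$ of one uniform sign we have the exact one-coordinate form of the Harris–Kleitman inequality [11]:
$$\mathbb Ef\,\mathbb Eg-\mathbb E(fg)=\tfrac14\bigl(f(+)-f(-)\bigr)\bigl(g(-)-g(+)\bigr).\tag{1}$$

Let $S_l$ be a sum of $l$ independent uniform signs. Put $b_l(h)=\Pr(S_l=h)$ and $T_l(h)=\Pr(S_l\ge h)$. For $h\equiv l$, conditioning on the last sign gives
$$b_l(h-2)=\Bigl(1+\frac{h-1}{l+1}\Bigr)b_{l+1}(h-1),\qquad b_l(h)=\Bigl(1-\frac{h-1}{l+1}\Bigr)b_{l+1}(h-1),\tag{2}$$
$$T_{l+1}(h-1)=T_l(h)+\tfrac12b_l(h-2),\qquad T_{l+1}(h+1)=T_l(h)-\tfrac12 b_l(h).\tag{3}$$

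**Lemma 1.** *Let $x\ge t+1$ and $x\equiv t+1$. Put $\bar u=T_{x+1}(t)$ and $p=b_x(t-1)/(2\bar u)$.*

*(a) We have*
$$T_x(t\mp1)=(1\pm p)\bar u,\qquad T_{x-1}(t)=\Bigl(1-\frac{t-1}{x}\,p\Bigr)\bar u,\qquad \frac{t-1}x\le\frac t{x+1}\le p<1.$$

*(b) If $l\in\{x,x+1\}$, $h>t$ and $h\equiv l$, then*
$$b_l(h-2)\ge\frac{l+2}{x+2}\cdot\frac{2p}{1-p}\,T_l(h).$$

*(c) For every even integer $c$,*
$$b_x(t-1-c)+b_x(t-1+c)\le\frac{2p}{1-p}\bigl(T_x(t+1-c)+T_x(t+1+c)\bigr).$$

*Proof.* (a) The identities follow from (2) and (3). The first shows that $p$ is the mean of one sign conditional on $S_{x+1}\ge t$. Hence $p\ge t/(x+1)$ by symmetry. Also $p<1$, because $T_x(t+1)>0$. For the other parts, note that
$$\frac{2p}{1-p}=\frac{b_x(t-1)}{T_x(t+1)}.$$

(b) We may assume $h\le l$. Put $i=(l-h)/2$, so that $i\le(x-t-1)/2$. Then
$$\frac{(l+2)T_l(h)}{b_l(h-2)}=\sum_{r=0}^i\,(l+2)\prod_{k=0}^r\frac{i+1-k}{l-i+k}.$$
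The right side increases with $i$. It decreases with $l$, since $(l+2)/(l-i)$ does. So it is at most its value at $l=x$, $h=t+1$, which is the assertion.

(c) Let $c=2k\ge0$. For $|h|\le x$ with $h\equiv x$,
$$\frac{b_x(h-c)}{b_x(h)}=F(h):=\prod_{i=0}^{k-1}\frac{\max(x+h-2i,\,0)}{x-h+2i+2}.$$
On the real interval $[-x,x]$, the function $F$ is a product of nonnegative nondecreasing convex functions, so it is convex. Hence $F(h)+F(-h)$ is nondecreasing on $[0,x]$. Since $b_x(h+c)=F(-h)b_x(h)$, summing over $t+1\le h\le x$ gives
$$T_x(t+1-c)+T_x(t+1+c)\ge\bigl(F(t-1)+F(1-t)\bigr)T_x(t+1).$$
This is (c). ∎

## 3. Removing a necessary coordinate

**Lemma 2.** *Let $D$ be an $s$-union down-set on the coordinates $\{i\}\cup V$, where $i$ is the first coordinate. Suppose $D$ is $(i,j)$-stable for every $j\in V$. Put*
$$D_\pm=\{\omega:(\pm,\omega)\in D\},\qquad \partial=D_-\setminus D_+,\qquad\partial_0=\{\omega\in\partial:S(\omega)=1-s\}.$$

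*(a) Changing a plus to a minus in a member of $D_-$ gives a member of $D_+$.*

*(b) If $\omega,\omega'\in D_-$ have fewer than $s$ common minuses, then both lie in $\partial$, they have no common plus, and $S(\omega)+S(\omega')=2(1-s)$.*

*(c) For $\sigma\in\{-1,1\}$ and $j\in V$, the family*
$$D^{\sigma,j}=D_+\cup\{\omega\in\partial:\sigma\cdot(S(\omega)+s-1)>0\}\cup\{\omega\in\partial_0:\omega_j=+\}$$
*is an $s$-union down-set on $V$.*

*(d) For independent uniform $\sigma$ and $j$,*
$$\mathbb E\,\mathbf 1_{D^{\sigma,j}}=\frac{\mathbf 1_{D_+}+\mathbf 1_{D_-}}2-\frac{s-1}{2|V|}\,\mathbf 1_{\partial_0}.$$
*The last term vanishes if $s=1$ or $|V|\equiv s$.*

*Proof.* Part (a) restates stability.

In (b), the $s$-union property of $D$ shows that neither vector is in $D_+$ and that they have exactly $s-1$ common minuses. Suppose they had a common plus. Changing it to a minus in $\omega$ would give a member of $D_+$ with only $s-1$ minuses in common with $\omega'$, which is impossible. The formula for the sum follows.

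For (c), the family is a down-set by (a). Suppose two of its members had fewer than $s$ common minuses. By the sum formula in (b), both would lie in $\partial_0$. They would then have a common plus at $j$, contradicting (b).

For (d), a point of $\partial\setminus\partial_0$ is kept with probability $\frac12$, and a point of $\partial_0$ with probability $\frac12\bigl(1-\frac{s-1}{|V|}\bigr)$. If $|V|\equiv s$, then $\partial_0$ is empty by parity. ∎

By Katona's theorem, the right side of the Theorem equals
$$\Pi(n)=\max\{T_a(t)T_{a'}(s):\ a\ge t,\ a'\ge s,\ a\equiv t,\ a'\equiv s,\ a+a'\le n\}.$$
We must show $\alpha(n,t,s)\le\Pi(n)$. If $n-t-s$ is even, then $\Pi(n+1)=\Pi(n)$ and $\alpha(n,t,s)\le\alpha(n+1,t,s)$. **So we assume from now on that $n-t-s$ is odd.**

Call $(U,D)$ a *pair* if $U$ is $t$-intersecting and $D$ is $s$-union. Its *value* is $\mu(U\cap D)$. The largest value is $\alpha(n,t,s)$, and pairs attaining it are *optimal*. A pair has *type* $(N_1,N_2)$ if $U$ depends only on the first $N_1$ coordinates and $D$ only on the last $N_2$.

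Fix a type $(N_1,N_2)$ of an optimal pair with **$N_1+N_2$ as small as possible**. The *reflection* $\omega\mapsto(-\omega_n,\dots,-\omega_1)$ preserves shiftedness and exchanges the roles of $(U,t,N_1)$ and $(D,s,N_2)$.

**Lemma 3.** *Some optimal pair of type $(N_1,N_2)$ consists of a shifted up-set $U$ and a shifted down-set $D$. Moreover,*
$$N_1\equiv t,\qquad N_2\equiv s,\qquad n-N_2\ge t,\qquad n-N_1\ge s.$$
*If $\min(t,s)=1$, then $N_1+N_2\le n$.*

*Proof.* Replace $U$ by its up-closure and $D$ by its down-closure. Then compress both simultaneously until both are shifted. The type is preserved, because $U$ is already $(i,j)$-stable when $j>N_1$, and $D$ is already $(i,j)$-stable when $i\le n-N_2$.

Apply Lemma 2 to $D$ on its $N_2\ge s$ coordinates. Suppose that $N_2\not\equiv s$, or that $s=1<N_2$. By Lemma 2(d) and (1), the expected value of $(U,D^{\sigma,j})$ is at least $\mu(U\cap D)$. This contradicts minimality. So $N_2\equiv s$, and $N_2=1$ if $s=1$.

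Some two members of $U\cap D$, possibly equal, have fewer than $s$ common minuses in the last $N_2-1$ coordinates. Otherwise we could replace $D$ by the projection of $U\cap D$ to those coordinates. By Lemma 2(b), these two members have no common plus in the last $N_2$ coordinates. Hence $n-N_2\ge t$.

Reflection gives the remaining assertions. In particular, if $s=1$ then $N_1+N_2\le(n-1)+1$. ∎

If $N_1+N_2\le n$, then $U$ and $D$ are independent, and Katona's theorem gives $\mu(U\cap D)\le\Pi(n)$. So assume $N_1+N_2>n$. Then $t,s\ge2$.

Split $[n]$ into consecutive intervals $X,M,Y$, with
$$|X|=x=n-N_2,\qquad |Y|=y=n-N_1,\qquad |M|=m+1.$$
Thus $U$ depends only on $X\cup M$, and $D$ only on $M\cup Y$. By Lemma 3,
$$x\ge t+1,\quad x\equiv t+1,\qquad y\ge s+1,\quad y\equiv s+1,\qquad m\ge0\text{ is even}.$$
Let $\bar u,p$ be as in Lemma 1. Let $\bar d=T_{y+1}(s)$ and $q=b_y(s-1)/(2\bar d)$ be the corresponding quantities for $(y,s)$.

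## 4. Height functions

A *height function* is an antisymmetric function $\Phi:\{-1,1\}^{N_1}\to t+2\mathbb Z$ that increases by $0$ or $2$ whenever a minus is changed to a plus. Put $U_\Phi=\{\Phi\ge t\}$.

**Lemma 4.** *Each $U_\Phi$ is a $t$-intersecting up-set. Every nonempty shifted $t$-intersecting family $U$ on $[N_1]$ is contained in $U_\Phi$ for some shifted height function $\Phi$.*

*Proof.* The sum $\Phi(\omega)+\Phi(\omega')=\Phi(\omega)-\Phi(-\omega')$ is at most twice the number of common pluses of $\omega$ and $\omega'$. This gives the first assertion.

For the second, put
$$\Psi(\omega)=\max_{\omega'\in U}\bigl(t-2\,|\{i:\omega'_i=+,\ \omega_i=-\}|\bigr).$$
This function has increments $0$ or $2$ and equals $t$ on $U$. It is shifted: if a left shift of $\omega$ lowers the term belonging to $\omega'$, then the same shift applies to $\omega'$ and restores that term. Since $U$ is $t$-intersecting, $\Psi(\omega)\le-\Psi(-\omega)$.

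Let $\Phi(\omega)$ be the median of $\Psi(\omega)$, $-\Psi(-\omega)$ and $S(\omega)$. All three functions are shifted, have increments $0$ or $2$, and take values in $t+2\mathbb Z$, since $N_1\equiv t$. The median inherits these properties. It is antisymmetric and at least $\Psi$. ∎

Call $\Phi$ *$l$-linear* if
$$\Phi(\omega)=\omega_1+\dots+\omega_l+\varphi(z,v),\qquad z=\omega_{l+1},\quad v=(\omega_{l+2},\dots,\omega_{N_1}).$$
Given this representation, call $v$ *flat at level $c$* if $\varphi(+,v)=\varphi(-,v)=c$. In that case $-v$ is flat at level $-c$.

A *rule* is an antisymmetric function $\eta$ from the flat points to $\{-1,0,1\}$ such that $\eta(v)\le\eta(v')$ whenever $v\le v'$ are flat at the same level. Define $\Phi^\eta$ by

* adding $2$ to $\varphi(+,v)$ when $\eta(v)=1$, and
* subtracting $2$ from $\varphi(-,v)$ when $\eta(v)=-1$.

In both cases the constant $c$ is replaced by $z+c+\eta(v)$.

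**Lemma 5.** *Let $\Phi$ be a shifted $l$-linear height function and $\eta$ a rule. Then $\Phi^\eta$ is an $l$-linear height function, and it is $(l+1)$-linear if $\eta$ is nowhere zero. It is shifted provided $\eta(v)\le\eta(v')$ whenever $v'$ is a left shift of $v$ and both are flat at the same level.*

*Proof.* Antisymmetry, parity, the linearity statements and the increments in the first $l+1$ coordinates are clear. By antisymmetry it suffices to check the other increments at $z=+$.

Let $v'$ arise from $v$ by changing a minus to a plus. Shiftedness gives
$$\varphi(-,v')\le\varphi(+,v).\tag{4}$$
If $\eta(v')=1$, then (4) shows that the old increment is $0$. So the new increment is always at most $2$.

If $\eta(v)=1$, then either $\varphi(+,v')\ge\varphi(+,v)+2$, or
$$\varphi(+,v')=\varphi(+,v)=\varphi(-,v)\le\varphi(-,v').$$
In the latter case $v'$ is flat at the same level as $v$, so $\eta(v')=1$. Hence the new increment is always nonnegative.

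Under the extra hypothesis, the argument of the preceding paragraph also applies when $v'$ is a left shift of $v$. Left shifts into coordinate $l+1$ are governed by (4), which the modification preserves. Left shifts into one of the first $l$ coordinates never decrease an $l$-linear height function. ∎

For $h>t$ with $h\equiv l$, put
$$G_l(h)=\frac{t-1}{2(l+2)}\,b_l(h-2)\quad\text{if }h\le l,\qquad G_l(h)=0\quad\text{if }h>l.$$

**Lemma 6 (nonzero levels).** *Let $\Phi$ be a shifted $l$-linear height function. There is a random rule $\eta$, equal to $0$ on level $0$ and to a constant $\pm1$ on each other level, with the following property. If $v$ is flat at level $\pm c$, where $c\ge1$, then passing from $\Phi$ to $\Phi^\eta$ increases the density of $U_\Phi$ conditional on $v$ by at least $G_l(t+c)$ in expectation. Every outcome $\Phi^\eta$ is shifted.*

*Proof.* Shiftedness follows from Lemma 5. Treat each $c$ separately, and put $h=t+c$. With probability $\pi$, set $\eta=1$ on level $-c$ and $\eta=-1$ on level $c$. Otherwise use the opposite signs.

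If $h>l$, take $\pi=0$. Nothing is lost, because the density on level $-c$ is $T_l(h)=0$.

If $h\le l$, take
$$\pi=\frac12-\frac{h-1}{2(l+1)}+\varepsilon,\qquad \varepsilon=\frac{(t-1)(l+h)}{2(l+1)(l+2)}.$$
Since $0\le\varepsilon\le\frac{t-1}{l+1}$ and $t<h\le l$, we have $0\le \pi\le1$. By (2) and (3), the expected gain on level $-c$ is
$$\tfrac12\pi\, b_l(h-2)-\tfrac12(1-\pi)b_l(h)=\varepsilon\, b_{l+1}(h-1)=G_l(h).$$
In the same way, the expected gain on level $c$ is
$$\Bigl(\frac{t-1}{l+1}-\varepsilon\Bigr)b_{l+1}(t-c-1)\ \ge\ \frac{(t-1)(l+4-h)}{2(l+1)(l+2)}\,b_{l+1}(h-3)=G_l(h).$$
The inequality uses $|t-c-1|\le h-3$, which holds because $t\ge2$ and $c\ge1$. ∎

Level zero is handled by using optimality.

**Lemma 7 (level zero).** *Let $(U_\Phi,D)$ be an optimal pair. Suppose that $\Phi$ is a shifted $l$-linear height function with $l+2\le N_1$, that all its flat points have level $0$, and that $D$ is a down-set not depending on the first $l+1$ coordinates.*

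*Write $(\omega_{l+2},\dots,\omega_{N_1})=(z,v)$. Let $Z$ be the set of $v$ for which $(+,v)$ or $(-,v)$ is flat. Let $d_\pm(v)$ be the density of $D$ conditional on $(\pm,v)$.*

*For the rule $\eta(z,v)=z$, the function $\Phi^\eta$ is shifted and $(l+1)$-linear. Moreover, for every function $d^*$ with $d_+\le d^*\le d_-$,*
$$\mathbb E\bigl[(\mathbf 1_{U_{\Phi^\eta}}-\mathbf 1_{U_\Phi})\,d^*(v)\bigr]\ \ge\ \frac{t-1}{2(l+1)}\,b_{l+1}(t-1)\;\mathbb E[\mathbf 1_Z\,d^*].$$

*Proof.* The first assertion follows from Lemma 5. For the second we may assume $Z\ne\emptyset$, so that $l\equiv t$.

Let $e(z,v)$ be the average of $\varphi$ over $\omega_{l+1}$. This function is antisymmetric and nondecreasing. It is zero at flat points and an odd integer elsewhere. Partition $Z$ into $Z_0,Z_+,Z_-$ according as $(e(-,v),e(+,v))$ equals $(0,0)$, $(0,1)$ or $(-1,0)$. Let $E_0,E_+,E_-$ be the expectations of $\mathbf 1_{Z_0}d^*$, $\mathbf 1_{Z_+}d^*$, $\mathbf 1_{Z_-}d^*$.

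By (3), at a flat point the rule value $1$ gains density $a_+=\frac12b_l(t-2)$, and the rule value $-1$ loses density $a_-=\frac12b_l(t)$.

The function $\eta'(z,v)=\operatorname{sign}\bigl(e(-,v)+e(+,v)\bigr)$ is also a rule. It cannot increase the value of an optimal pair, so
$$a_+E_+\le a_+\mathbb E[\mathbf 1_{Z_+}d_-]\le a_-\mathbb E[\mathbf 1_{Z_-}d_+]\le a_-E_-.$$
Twice the left side of the desired inequality equals
$$(a_+-a_-)E_0+a_+E_--a_-E_+=(a_+-a_-)(E_0+E_++E_-)+(a_-E_--a_+E_+).$$
The last bracket is nonnegative, and $a_+-a_-=\frac{t-1}{l+1}b_{l+1}(t-1)$ by (2). ∎

## 5. A normal form, and the case $m=0$

Start with the pair from Lemma 3 and enlarge $U$ to $U_\Phi$ by Lemma 4. For $l=0,1,\dots,x-1$ in turn, do the following.

1. Apply Lemma 6. Since $D$ does not depend on $X$, the expected value does not decrease. Choose an outcome that is still optimal. All its flat points have level $0$.
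2. If $l\le x-2$, apply Lemma 7 with $d^*=d_+=d_-$. The pair remains optimal, and the height function becomes $(l+1)$-linear.

At the end, **$\Phi$ is shifted and $(x-1)$-linear, and all its flat points have level $0$.** This procedure does not change $D$. Now apply the reflected procedure to $D$, which does not change $U$. We keep the resulting optimal pair for the rest of the proof.

For $\zeta\in\{-1,1\}^M$, let $e(\zeta)$ be the average of $\Phi$ over the coordinates in $X$. The function $e$ is antisymmetric and nondecreasing, with increments at most $2$. Each of its values is zero or an odd integer. Reflection gives a function $f$ for $D$ with the same properties, except that $f$ is nonincreasing. The conditional densities are
$$\mu(U\mid\zeta)=\begin{cases}T_x(t-e(\zeta)),&e(\zeta)\ne0,\\ T_{x-1}(t),&e(\zeta)=0,\end{cases}\qquad
\mu(D\mid\zeta)=\begin{cases}T_y(s-f(\zeta)),&f(\zeta)\ne0,\\ T_{y-1}(s),&f(\zeta)=0.\end{cases}\tag{5}$$

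Suppose $m=0$, so that $M$ is a single coordinate. By minimality both families depend on it. Hence $e(\pm)=\pm1$ and $f(\pm)=\mp1$, and Lemma 1(a) gives
$$\mu(U\cap D)=(1-pq)\,\bar u\bar d.$$
By reflection we may assume $p\ge q$. Then $p\ge(s-1)/y$, so
$$\mu(U\cap D)\le\bar u\Bigl(1-\frac{s-1}y\,q\Bigr)\bar d=T_{x+1}(t)\,T_{y-1}(s)\le\Pi(n).$$
This proves the Theorem when $m=0$.

## 6. The case $m\ge2$ is impossible

We construct a random pair of type $(N_1,N_2-1)$ whose expected value is at least $\mu(U\cap D)$. This will contradict the minimality of $N_1+N_2$.

### 6.1. Choosing the direction

Put
$$A=\frac{t-1}{x+2},\qquad B=\frac{s-1}{y+2}.$$
By reflection we may assume
$$Ap\ge Bq.\tag{6}$$
Define also
$$B_0=\frac{s-1}{y+m},\qquad P=\frac{s-1}{y+1},\qquad\Gamma=\frac{Ap}{1-p}.$$
Lemma 1(a) gives $p\ge A$ and
$$p^2\ge Ap\ge Bq\ge\frac{(s-1)s}{(y+2)(y+1)}\ge P^2.$$
Since $s\ge2$, we have $1+P\ge\frac{y+2}{y+1}$. Consequently
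$$B_0\le B\le P\le p<1,\qquad \frac\Gamma q\ \ge\ \frac{\Gamma(1-Ap)}q\ \ge\ B(1+P)\ \ge\ P.\tag{7}$$
The middle inequality on the right uses (6) and $1-Ap\ge1-p^2$.

The definition of $G_l$ and Lemma 1(b) give
$$G_x(t+1)=Ap\,\bar u,\qquad G_l(h)\ge\Gamma\,T_l(h)\quad\text{for }l\in\{x,x+1\},\ h>t,\ h\equiv l.\tag{8}$$

### 6.2. Edges and boundary weights

Write the coordinates in $M$ as $(z,v)$, where $z=\omega_{x+1}$ and $v\in\{-1,1\}^m$. Let $u_\pm(v)$ and $d_\pm(v)$ be the densities of $U$ and $D$ conditional on $(\pm,v)$. Put
$$u=\frac{u_++u_-}2,\qquad\delta=\frac{u_+-u_-}2,\qquad d=\frac{d_++d_-}2.$$

The *edge* of $v$ is $(e(-,v),e(+,v))$. Its *centre* $\bar e(v)$ is the average of the two entries. The function $\bar e$ is antisymmetric and nondecreasing, with increments at most $2$. Every edge is of one of three kinds:

* *steep*: $(c-1,c+1)$ with $c$ even;
* *constant*: $(c,c)$ with $c$ odd;
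* *null*: $(0,0)$, $(0,1)$ or $(-1,0)$.

The edges of $v$ and $-v$ are of the same kind.

Apply the notation of Lemma 2 to $D$ on $M\cup Y$. Points of $\partial_0$ have the form $(v,\xi)$ with $\xi\in\{-1,1\}^Y$. Put
$$\nu(v)=\Pr_\xi\bigl((v,\xi)\in\partial_0\bigr),\qquad\beta(v)=\frac{s-1+S(v)}y.$$
Then $\nu\le d_--d_+$. If $(v,\xi)\in\partial_0$, the proportion of pluses in $\xi$ is $\frac12(1-\beta(v))$. In particular, $|\beta(v)|\le1$ whenever $\nu(v)>0$.

**Lemma 8.** *For every $v$,*
$$2\bigl(d_+(v)+d_+(-v)\bigr)\ge\frac{1-q}q\bigl(\nu(v)+\nu(-v)\bigr).\tag{9}$$
*For every antisymmetric nondecreasing real function $\lambda(v)$, with positive and negative parts $\lambda^+,\lambda^-\ge0$,*
$$\mathbb E_v\bigl[(\lambda^+u_+-\lambda^-u_-)\,\nu\bigr]\le0.\tag{10}$$

*Proof.* For (9), use $\nu\le d_--d_+$ and (5). There are three possibilities.

* If $f(+,v)=f(-,v)$, the right side is zero.
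* If $(f(+,v),f(-,v))=(c-1,c+1)$ with $c$ even, the corresponding values at $-v$ are $(-c-1,-c+1)$. Apply Lemma 1(c) to $(y,s)$.
* Otherwise the values at $v$ and $-v$ are $(0,1)$ and $(-1,0)$, in some order. Then $\nu(v)+\nu(-v)\le 2q\bar d$, while $d_+(\pm v)\ge(1-q)\bar d$.

For (10), first suppose that $\lambda$ takes values in $\{-1,0,1\}$. For each $(v,\xi)\in\partial_0$, add $(+,v,\xi)$ to $D$ if $\lambda(v)=1$, and delete $(-,v,\xi)$ if $\lambda(v)=-1$.

The new family is $s$-union. Indeed, a violation would involve an added point $(+,v,\xi)$ and some member $(z',v',\xi')$. By Lemma 2(b), $(v',\xi')\in\partial_0$ and $v'\le-v$. Then $\lambda(v')=-1$, so no point $(z',v',\xi')$ belongs to the new family.

The change in value is half the left side of (10), so optimality gives (10). For general $\lambda$, apply this to $\operatorname{sign}(\lambda)\mathbf 1_{\{|\lambda|>r\}}$ and integrate over $r>0$. ∎

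### 6.3. First step

Choose a uniform sign $\sigma$. Independently, choose $j$ uniformly among the last $y+m$ coordinates. Put $D_1=D^{\sigma,j}$. By Lemma 2(d), its expected density conditional on $v$ is
$$d^*=d-\tfrac12B_0\nu,\qquad\text{and}\qquad d_++\tfrac12(1-B_0)\nu\le d^*\le d_-.$$
Using (9) and $B_0q\le Ap$, we obtain
$$2\bigl(d^*(v)+d^*(-v)\bigr)\ge\frac{1-Ap}q\bigl(\nu(v)+\nu(-v)\bigr).\tag{11}$$

Next modify $\Phi$. Apply Lemma 7 to the optimal pair $(U,D)$, with $l=x-1$ and this function $d^*$. This turns every null edge into $(-1,1)$ and leaves the other edges unchanged. The flat points of the resulting $x$-linear function are exactly the $v$ with constant edges, and their levels are odd. Apply Lemma 6 with $l=x$, independently of $\sigma$ and $j$.

The result is a random shifted height function
$$\Phi_1=\omega_1+\dots+\omega_{x+1}+e_1(v).$$
On steep edges $e_1=\bar e$, and on constant edges $e_1=\bar e\pm1$. Put $U_1=U_{\Phi_1}$. Its density conditional on $v$ is
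$$W(v)=T_{x+1}(t-e_1(v)).$$

Define
$$g(v)=\begin{cases}0&\text{on steep edges},\\ G_x(t+|\bar e(v)|)&\text{on constant edges},\\ Ap\,\bar u&\text{on null edges}.\end{cases}$$
The constant in Lemma 7 is $\frac{t-1}xp\bar u\ge Ap\bar u$. So Lemmas 6 and 7 give
$$\mathbb E\,\mu(U_1\cap D_1)\ge\mathbb E_v[(u+g)d^*].$$
By (1),
$$\mu(U\cap D)=\mathbb E_v\bigl[ud-\tfrac12\delta(d_--d_+)\bigr]\le\mathbb E_v\bigl[ud-\tfrac12\delta\nu\bigr].$$
Therefore
$$2\bigl(\mathbb E\,\mu(U_1\cap D_1)-\mu(U\cap D)\bigr)\ge\mathbb E_v\bigl[(\delta-B_0u)\nu+2gd^*\bigr].\tag{12}$$

### 6.4. Second step

If $j\notin Y$, put $(U_2,D_2)=(U_1,D_1)$. If $j\in Y$, which happens with probability $y/(y+m)$, we remove one more coordinate. Write $v=(v_1,w)$, where $v_1$ occupies coordinate $k=x+2$.

**Modifying $D_1$.** The family $D_1$ is $(k,i)$-stable for every $i>k$ with $i\ne j$. This holds because $D_+$ and $D_-$ are shifted, and such a shift preserves both the coordinate sum and coordinate $j$.

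The family $C_{kj}D_1$ is $(k,j)$-stable, and it is still $(k,i)$-stable for those $i$. To see this, take a member with $(\omega_k,\omega_i)=(-,+)$. Since $\omega_k=-$, it belongs to $D_1$, and hence so does its $(k,i)$-shift. That shift has a plus at $k$, so it stays in the family under $C_{kj}$.

The compression does not change densities conditional on $w$. Apply Lemma 2 to $C_{kj}D_1$, with fresh randomness, to remove coordinate $k$. Since $N_2-2\equiv s$, the last term in Lemma 2(d) vanishes. We obtain an $s$-union family $D_2$ on the last $N_2-2$ coordinates whose expected density conditional on $w$ equals that of $D_1$.

**Modifying $U_1$.** Independently, apply Lemma 6 to $\Phi_1$ with $l=x+1$, and call the resulting family $U_2$. For $v=(v_1,w)$, define
$$\gamma(v)=\begin{cases}\Gamma\,T_{x+1}(t+|c|)&\text{if }e_1(+,w)=e_1(-,w)=c\ne0,\\0&\text{otherwise},\end{cases}$$
$$\delta_1(v)=\frac{W(+,w)-W(-,w)}2.$$
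Both depend only on $w$ and $\Phi_1$. By (8), passing from $U_1$ to $U_2$ increases the density conditional on $w$ by at least $\gamma$ in expectation.

**The gain.** Let $d_1(v)$ be the density of $D_1$ conditional on $v$. Given $\Phi_1,\sigma,j$, identity (1) shows that twice the expected gain in value from this step is at least
$$\mathbb E_v\bigl[\delta_1\cdot\bigl(d_1(-,w)-d_1(+,w)\bigr)+2\gamma\, d_1(v)\bigr].$$
We now average over $\sigma$ and over $j\in Y$. The average of $2d_1$ is at least $2d_++(1-\beta)\nu$.

To bound $d_1(-,w)-d_1(+,w)$, consider the following two disjoint events for $\xi$:

* $(-,w,\xi)\in\partial_0$ and $\xi_j=+$;
* $(+,w,\xi)\in\partial_0$ and $\xi_j=-$.

In either event, Lemma 2(a) gives $(-,w,\xi)\in D_1$ and $(+,w,\xi)\notin D_1$. Since $D_1$ is a down-set, the average of $d_1(-,w)-d_1(+,w)$ is at least $\mathbb E_{v_1}[(1+v_1\beta)\nu]$.

Hence, given $\Phi_1$ and the event $j\in Y$, twice the expected gain is at least $\mathbb E_vR(v)$, where
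$$R=\delta_1(1+v_1\beta)\,\nu+\gamma\bigl(2d_++(1-\beta)\nu\bigr).\tag{13}$$
Every term in (13) is nonnegative.

### 6.5. The gains cover the loss

Define the antisymmetric nondecreasing function
$$\lambda(v)=\operatorname{sign}(\bar e(v))\cdot\begin{cases}0,&|\bar e(v)|<1,\\ pB_0,&|\bar e(v)|=1,\\ B_0,&|\bar e(v)|\ge2.\end{cases}$$
Put
$$K=(\delta-B_0u+\lambda^+u_+-\lambda^-u_-)\,\nu+2gd^*,\qquad H=K+\frac y{y+m}\,\mathbb E_{\Phi_1}R.$$
By (10), (12) and (13),
$$2\bigl(\mathbb E\,\mu(U_2\cap D_2)-\mu(U\cap D)\bigr)\ge\mathbb E_vH(v).\tag{14}$$

**Lemma 9.** *For every $v$ we have $H(v)+H(-v)\ge0$.*

*Proof.* Call the bracket multiplying $\nu$ in $K$ the *coefficient*. We may assume $\bar e(v)\le0$.

**Case 1: the edge is $(-1,1)$.** At both $v$ and $-v$ we have $\lambda=0$ and $\delta=pu\ge B_0u$. So $K(\pm v)\ge0$.

**Case 2: the edge is null or is $(-1,-1)$.** We first bound the coefficients at $v$ and $-v$, using Lemma 1(a). On a null edge the coefficient is
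$$\delta-B_0u\ge-B_0u_-\ge-B_0T_{x-1}(t)\ge-B(1-Ap)\bar u.$$
On the edges $(1,1)$ and $(-1,-1)$ it equals $-B_0(1-p^2)\bar u$, which is also at least $-B(1-Ap)\bar u$.

In this case $g(\pm v)=Ap\bar u$, by (8). So (11) and (6) give
$$K(v)+K(-v)\ge\Bigl(\frac{Ap}q-B\Bigr)(1-Ap)\,\bar u\,\bigl(\nu(v)+\nu(-v)\bigr)\ge0.$$

**Case 3: $\bar e(v)\le-2$.** Functions written without an argument are evaluated at $v$. The coefficient at $-v$ is nonnegative, because $\lambda(-v)=B_0$ and $u_+(-v)\ge u(-v)$. The coefficient at $v$ is $(1+B_0)\delta-2B_0u$. Put
$$\tau=1-P-\frac{m-2}{y+1}.$$
We claim that
$$K(v)+K(-v)\ge-B_0\tau\,u\nu.\tag{15}$$

If the edge is steep, Lemma 1(b) gives $\delta\ge\frac p{1-p}u_-$. Equivalently $\delta\ge pu$, so $\delta\ge Pu$. The coefficient at $v$ is therefore at least
$$B_0u\Bigl(\frac{y+m}{y+1}+P-2\Bigr)\ge-B_0\tau u.$$

If the edge is constant, then $g(\pm v)\ge\Gamma u$ by (8). By (11) and (7),
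$$K(v)+K(-v)\ge\bigl(B(1+P)-2B_0\bigr)u\nu.$$
Moreover,
$$\frac{B(1+P)}{B_0}=(1+P)\Bigl(1+\frac{m-2}{y+2}\Bigr)\ge1+P+\frac{m-2}{y+1}=2-\tau.$$
This proves (15).

If $\tau\le0$ we are done. Otherwise put $\beta_*=(s+m-4)/y$. Then $0\le\beta_*<1$ and
$$B_0\tau=\frac y{y+m}\,P(1-\beta_*).$$
The edge of $v$ is steep or constant, so $\mathbb E_{\Phi_1}W\ge u$. It therefore suffices to show, for every outcome of $\Phi_1$, that
$$R(v)+R(-v)\ge P(1-\beta_*)\,W\nu.\tag{16}$$

We use two observations. First, $\bar e(-v)-\bar e(v)\ge4$, so $v$ has at least two minuses. Hence $S(v)\le m-4$ and $\beta\le\beta_*$. Second, $e_1(v)\le-2$, because a constant edge in this case has centre at most $-3$.

*Suppose $e_1(+,w)=e_1(-,w)$.* Then $\gamma(v)=\gamma(-v)=\Gamma W$. By (13), (9) and (7),
$$R(v)+R(-v)\ge\Gamma W\Bigl(\frac{1-q}q+1-\beta\Bigr)\nu=\frac\Gamma q(1-\beta q)\,W\nu\ge P(1-\beta_*)W\nu.$$

*Suppose $e_1(+,w)=e_1(-,w)+2$.* Since $e_1(-,w)\le-2$, Lemma 1(b) with $l=x+1$ gives $\delta_1\ge\frac p{1-p}W(-,w)$. As $W(+,w)=W(-,w)+2\delta_1$ and $p\ge P$, it follows that
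$$\delta_1\ge P\,W(-,w)\qquad\text{and}\qquad\delta_1\ge\frac P{1+P}\,W(+,w).$$
If $v_1=-$, then
$$R(v)\ge P(1-\beta)W\nu\ge P(1-\beta_*)W\nu.$$
If $v_1=+$, then $S(v)\ge2-m$. Using $s\geq2$, we get $\beta\ge\frac{s-1}y-\frac{m-2}y\ge P-\beta_*$. Hence
$$R(v)\ge P\,\frac{1+\beta}{1+P}\,W\nu\ge P(1-\beta_*)W\nu.$$

This proves (16) and the lemma. ∎

By (14) and Lemma 9, some outcome $(U_2,D_2)$ has value at least $\mu(U\cap D)$, and is therefore optimal. Every outcome has type $(N_1,N_2-1)$. This contradicts the minimality of $N_1+N_2$.

So either $N_1+N_2\le n$ or $m=0$. In both cases we have shown $\alpha(n,t,s)\le\Pi(n)$. The product construction gives the reverse inequality, and the Theorem is proved. ∎

## References

1. R. Ahlswede and L. H. Khachatrian, The complete intersection theorem for systems of finite sets, *European J. Combin.* 18 (1997), 125–136.
2. R. Ahlswede and L. H. Khachatrian, A pushing-pulling method: new proofs of intersection theorems, *Combinatorica* 19 (1999), 1–15.
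3. C. Bang, H. Sharp and P. Winkler, On families of finite sets with bounds on unions and intersections, *Discrete Math.* 45 (1983), 123–126.
4. F. Chang, P. Frankl and J. Wang, Proving the optimality of the product construction for the intersection–union problem, arXiv:2610.25049 (2026).
5. D. E. Daykin and L. Lovász, The number of values of a Boolean function, *J. London Math. Soc.* (2) 12 (1976), 225–230.
6. Y. Filmus, The weighted complete intersection theorem, *J. Combin. Theory Ser. A* 151 (2017), 84–101.
7. P. Frankl, The proof of a conjecture of G. O. H. Katona, *J. Combin. Theory Ser. A* 19 (1975), 208–213.
8. P. Frankl, The shifting technique in extremal set theory, in *Surveys in Combinatorics 1987*, 81–110.
9. P. Frankl and A. Kupavskii, Intersection problems and a correlation inequality for integer sequences, arXiv:2408.08221 (2024).
10. P. Frankl and J. Wang, Intersection-union families; results quoted as reported in [4, 9].
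11. T. E. Harris, A lower bound for the critical probability in a certain percolation process, *Proc. Cambridge Philos. Soc.* 56 (1960), 13–20; D. J. Kleitman, Families of non-disjoint subsets, *J. Combin. Theory* 1 (1966), 153–155.
12. P. Gupta, Y. Mogge, S. Piga and B. Schülke, $r$-cross $t$-intersecting families via necessary intersection points, *Bull. London Math. Soc.* 55 (2023), 1447–1458.
13. G. O. H. Katona, Intersection theorems for systems of finite sets, *Acta Math. Acad. Sci. Hungar.* 15 (1964), 329–337.
14. P. D. Seymour, On incomparable collections of sets, *Mathematika* 20 (1973), 208–209.
15. Y. Wu, Z. Liu, L. Feng and Y. Li, Two results on set families: Sturdiness and intersection, *J. Combin. Theory Ser. A* 220 (2026), 106153.
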